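\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\OG}{\mathcal O_\Gamma}
\newcommand{\Y}{\mathcal Y}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\tX}{\widetilde X}

\begin{document}
\title[Fixed point sets for right-angled Artin groups]{Contractibility of fixed point sets of outer and auter space for right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_\Gamma$ be a right-angled Artin group. We prove that every finite subgroup of $Out(A_\Gamma)$ has a nonempty contractible fixed point set in the outer space $\OG$ of Bregman, Charney and Vogtmann, so that $\OG=\underline EOut(A_\Gamma)$. The corresponding statements hold for the untwisted subgroup acting on its spine $K_\Gamma$, and for $Aut(A_\Gamma)$. This answers a question and proves a conjecture of those authors, and extends Jensen's theorem on auter space from free groups to all right-angled Artin groups. The proof uses minimal cuts for a convex family of norms.
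\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a finite simplicial graph with vertex set $V$, and let $A=A_\Gamma$ be the group generated by $V$ in which adjacent vertices commute. If $\Gamma$ has no edges, then $Out(A)$ acts on outer space \cite{CV} and $Aut(A)$ acts on auter space \cite{HV}. Finite subgroups have contractible fixed point sets in outer space by Krsti\'c and Vogtmann \cite{KV} and White \cite{W}, and in auter space by Jensen \cite{J}.

We recall the spaces available for general $\Gamma$; details are in \cite{CSV,BCV1}. Let $\Gamma^\pm$ be the graph on $V^\pm=V\cup V^{-1}$ in which commuting letters are joined unless they are equal or inverse. A \emph{$\Gamma$-partition} based at $v$ divides the components of $\Gamma^\pm-lk(v)^\pm$ into two sides, each with at least two letters, and separates $v$ from $v^{-1}$. Two $\Gamma$-partitions are compatible if they have adjacent bases or a pair of disjoint sides. A compatible collection $\Pi$ determines a blowup of the Salvetti complex, with one hyperplane for each element of $V\cup\Pi$. These cube complexes are the \emph{$\Gamma$-complexes}. The \emph{untwisted} subgroup $U(A)\le Out(A)$ is generated by all the Laurence--Servatius generators except the transvections between adjacent vertices. It acts properly and cocompactly on the realization $K_\Gamma$ of the poset of $\Gamma$-complexes with untwisted markings, ordered by hyperplane collapse.

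A \emph{skewed} $\Gamma$-complex has its cubes replaced by certain parallelotopes, described in Section \ref{walls}, and is locally CAT(0). Those with untwisted markings form a space $\mathcal T_\Gamma$, with one cell for each vertex of $K_\Gamma$. Outer space $\OG$ consists of arbitrarily marked skewed $\Gamma$-complexes up to marked isometry, with the equivariant Gromov--Hausdorff topology. By \cite[Theorem 1.1 and \S7]{BCV1}, the natural map $\Theta:\mathcal T_\Gamma\to\OG$ is a surjective fibration, $\OG$ is contractible, and $Out(A)$ acts on it with finite stabilizers.

Let $U^0(A)\le U(A)$ be generated by inversions, folds and partial conjugations. Hensel and Kielak \cite{HK} realized its finite subgroups on cube complexes. Bregman, Charney and Vogtmann \cite{BCV2} showed that these subgroups fix points of $K_\Gamma$, and conjectured that their fixed point sets are contractible. In \cite{BCV1} they ask whether $\OG$ is an $\underline EOut(A)$-space. Even the existence of fixed points is left open in \cite{BCV2} once graph automorphisms or twists are allowed. We prove the following, where contractible includes nonempty.

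\begin{thm}\label{main}
For every $\Gamma$ and every finite subgroup $G$ of $Out(A_\Gamma)$, the fixed point set $\OG^G$ is contractible. If $G\le U(A_\Gamma)$, then $K_\Gamma^G$ is contractible too. Thus $\OG$ is an $\underline EOut(A_\Gamma)$-space and $K_\Gamma$ is a cocompact $\underline EU(A_\Gamma)$-space.
\end{thm}

A basepoint can be recorded by attaching a loop. Let $\Gamma'$ be $\Gamma$ with an isolated vertex $t$ added, and let $\iota$ invert $t$. Then $Aut(A)$ embeds in $Out(A*\langle t\rangle)$ and commutes with $\iota$ (cf. \cite{Ab}, where an untwisted auter space is built inside $K_{\Gamma'}$). Put $\mathcal A_\Gamma=\mathcal O_{\Gamma'}^\iota$ and $K^*_\Gamma=K_{\Gamma'}^\iota$. Theorem \ref{main}, applied to $G\times\langle\iota\rangle$, gives

\begin{cor}\label{aut}
For every finite subgroup $G$ of $Aut(A_\Gamma)$, the set $\mathcal A_\Gamma^G$ is contractible. If $G$ is untwisted, so is $(K_\Gamma^*)^G$.
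\end{cor}

When $\Gamma$ has $n$ vertices and no edges, $\iota$ fixes a subgraph of rank $n$ in each graph of $K^*_\Gamma$, and the remainder is one loop. So $K^*_\Gamma$ is the spine of auter space, without separating edges, and we recover the theorem of \cite{J}.

Instead of reducing one norm by Whitehead moves, as in \cite{CV,KV,J}, we show that each norm in a convex family selects a canonical $\Gamma$-complex. Thin cuts and their uncrossing go back to Dicks and Dunwoody \cite{DD}, and counting separated pairs at all distances goes back to Bergman \cite{Be}. That twist-minimal hyperplanes are determined by the metric is due to \cite{BCV1}; we reprove it in the form we need. The theorem on $\Theta$ is used only to see that certain coordinates on $\OG$ are continuous.

\section{Norms and Cuts}

We may assume that $\Gamma$ has at least two vertices. A \emph{parabolic} subgroup is a conjugate of a subgroup generated by vertices. These are closed under intersections and under taking roots, and none is conjugate to a proper subgroup of itself \cite{AM}. Let $\overline V$ be the set of conjugates of vertices. The centralizer of $v\in\overline V$ is $S_v=\langle v\rangle\times L_v$, where $L_v$ is the corresponding conjugate of the link subgroup. A parabolic subgroup of $S_v$ either contains $v$ or lies in $L_v$.

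Write $u\preceq v$ if $S_u\subseteq S_v$, and $u\prec v$ if the inclusion is proper. Call $v$ \emph{dominant} if $u\preceq v$ for some $u\ne v$, and \emph{minimal} otherwise; these are the twist-dominant and twist-minimal vertices of \cite{BCV1}. If $v$ is dominant and $w$ does not commute with $v$, then $L_v\not\subseteq S_w$, since such a $u$ lies in $L_v-S_w$. Also
\begin{equation}\label{conj}
u\preceq v\ \hbox{ and }\ aua^{-1}\in S_v\quad\Longrightarrow\quad a\in S_v,
\end{equation}
because $v$ then commutes with $ava^{-1}$.

The groups $L_v$ are the \emph{cut groups}, and the $S_v$ with $v$ dominant are the \emph{star groups}. In either case $v$ is a \emph{base} of the group. A dominant $v$ is the only base of $L_v$. Checking generators shows that untwisted automorphisms permute the cut groups, and that all automorphisms permute the star groups and the cut groups with minimal base. Two of these groups \emph{interact} if they have noncommuting bases or are the same cut group.

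Let $\Omega$ be a free $A$-set with finitely many orbits, and let $P$ be parabolic. A subset of $\Omega$ is \emph{$P$-finite} if it lies in finitely many $P$-orbits. For $p:\Omega\to\R$ put $dp(x,x')=p(x')-p(x)$. We call $p$ a \emph{$P$-potential} if $dp$ is $P$-invariant and each $A$-orbit of pairs contains only finitely many $P$-orbits on which $dp\neq0$. Then $p(ax)=p(x)+\chi(a)$ for a homomorphism $\chi:P\to\R$, the \emph{period}. A potential of period zero takes finitely many values. A \emph{$P$-cut} is a subset whose indicator function is a $P$-potential, and we identify the two.

The \emph{class} of $p$ is its image modulo constants and $P$-invariant functions with $P$-finite support. The space $\mathcal H(P)$ of classes does not depend on $\Omega$. For a cut group, a \emph{wall} is the class of a cut, up to sign. If $P\le P'$, the \emph{transfer} of $p$ is the $P'$-potential, defined up to a constant, with differential $\sum_{a\in P'/P}a\,dp$.

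\begin{lemma}\label{ends}
Let $p$ be a $P$-potential and $w\in\overline V-P$.
\begin{enumerate}
\item As $n\to\pm\infty$, $p(w^nx)$ is eventually equal to a value $p(w^\pm)$ independent of $x$. The period vanishes on $P\cap S_w$.
\item If $L_w\not\subseteq P$, then $p(w^+)=p(w^-)$, and $p$ takes this value on every $S_w$-finite set, apart from a $(P\cap S_w)$-finite subset.
\end{enumerate}
\end{lemma}

\begin{proof}
The pairs $(w^nx,w^nx')$ lie in distinct $P$-orbits, so $dp$ vanishes on all but finitely many. This gives (1). In (2), $M=P\cap S_w$ has infinite index in $L_w$. On an orbit of $S_w$, $p$ descends to the Schreier graph $\Z\times(M\backslash L_w)$ and changes along only finitely many edges. This graph is one-ended.
\end{proof}

In particular, suppose $P$ and $P'$ have noncommuting bases and $P'\not\subseteq P$. Then $p$ takes a single value $p(P')$ on each $P'$-finite set, apart from a $(P\cap P')$-finite subset.

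Let $\theta(p):A\to\R$ be the period of the transfer of $p$ to $A$, so that $\theta(p)(g)=\sum_{a\in P\backslash A}dp(ax,agx)$. For $w\in V$, group the terms by the orbits of $w$ on $P\backslash A$. The orbit of $Pa$ contributes $\chi(w')$ if $w'=awa^{-1}\in P$, and $p(w'^+)-p(w'^-)$ otherwise. Lemma \ref{ends} and \eqref{conj} now give the following for $v,w\in V$.
\begin{itemize}
\item If $P=L_v$, the period is zero, and $\theta(p)(w)=0$ unless $lk(w)\subseteq lk(v)$. The restriction $\bar\theta(p)$ of $\theta(p)$ to the normalizer $N(P)$ thus records just the values on the vertices with the same link as $v$.
\item If $P=S_v$ is a star group, then $\theta(p)(w)=0$ unless $lk(w)\subseteq st(v)$. For $w\in st(v)$ we have $\chi(w)=\theta(p)(w)$ if $w\preceq v$, and $\chi(w)=0$ otherwise.
\end{itemize}
A set of cuts or walls \emph{spans} if, for each cut group under consideration, its values of $\bar\theta$ span all the possible values. A \emph{basis} is a minimal spanning set of $A$-orbits of walls.

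Give $\Omega$ the structure of a connected, locally finite, $A$-invariant graph. A \emph{weight} is a positive, symmetric, $A$-invariant function $c$ on pairs with $\sum_{x'}c(x,x')d(x,x')<\infty$. It defines the \emph{norm}
$$\|p\|=\|p\|_c=\sum_{\{x,x'\}\bmod P}c(x,x')\,|dp(x,x')|.$$
If the period is zero then $\|p\|=\int\|\{p>r\}\|\,dr$. If the period is integral then $\|p\|=\int_0^1\|\lfloor p+r\rfloor\|\,dr$.

For a cut group $P$, a $P$-cut $H$ is \emph{thin} if $\bar\theta(H)$ is not in the span of the $\bar\theta(H')$ with $\|H'\|<\|H\|$. A potential is \emph{taut} if it is a thin cut, or if it is an integer-valued potential for a star group and has least norm among those with its period. In the second case it also has least norm among real potentials with that period.

\begin{lemma}\label{finite}
Let $\mathcal N$ be the convex hull of finitely many weights. Let $\Lambda$ be a set of nonzero integral periods of star groups, finite modulo $A$, and consider only these periods. For each $c\in\mathcal N$, the thin cuts span and each $\chi\in\Lambda$ is the period of a taut potential. Modulo $A$ and constants, only finitely many potentials are taut for some $c\in\mathcal N$. If $c'$ is near $c$, everything taut for $c'$ is taut for $c$.
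\end{lemma}

\begin{proof}
Let $|p|$ be the sum of $|dp|$ over the edges of $P\backslash\Omega$. Uniformly on $\mathcal N$, we have $\|p\|\ge\delta|p|$ for some $\delta>0$, and the pairs at distance at least $r$ contribute at most $\eta(r)|p|$, where $\eta(r)\to0$. Choose $B$ so that, for all $c$, the cuts of norm at most $B$ span and each $\chi$ is the period of an integer potential of norm at most $B$.

Fix a finite subgraph $o$ of $P\backslash\Omega$. For a star group, let it carry loops representing generators of $P$. For a cut group $L_v$ with $v\in V$, let it contain a path from a fixed $x$ to $wx$ for each $w\in V$ with $L_w=L_v$. If $p$ has period in $\Lambda$, or is a cut with $\bar\theta\ne0$, then after translation by $N(P)$ the support of $dp$ meets $o$.

Suppose such an integer $p$ has $\|p\|\le B$. Its support has at most $B/\delta$ edges. So for each $r$ there is an $R$ such that, if the support leaves the $R$-neighborhood of $o$, it splits into two nonempty parts, the second at distance more than $r$ from both $o$ and the first. Since $A$ is finitely presented, for large $r$ both parts are differentials. Thus $p=f+f'$ with $f,f'$ integer potentials, and
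$$\|f\|+\|f'\|\le\|p\|+2\eta(r)B/\delta.$$
For large $r$, both norms are therefore at most $\|p\|-\delta/2$. For a star group, $f$ has the same period as $p$. For a cut group, $\bar\theta(p)$ is a sum of values of $\bar\theta$ on level cuts of $f$ and $f'$, which have norm at most $\|p\|-\delta/2$.

Only finitely many $p$ remain, and the reduction reaches them in boundedly many steps. This proves existence and finiteness. The last assertion holds because failing to be taut is an open condition on $c$.
\end{proof}

\begin{lemma}[Pushing Lemma]\label{push}
Let $p$ be a taut $P$-potential and $M$ a proper parabolic subgroup of $P$. Let $C$ be an $M$-cut meeting each $P$-orbit in an $M$-finite set. If $p$ is a cut $H$, assume $C\subseteq H$. Among the $M$-orbits of pairs with $x\in C$ and $x'\notin C$, let $n_-$ be the total weight of those with $p(x')<p(x)$, and $n_+$ that of the rest. Then $n_-\le n_+$.
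\end{lemma}

\begin{proof}
The sum $f=\sum_{a\in P/M}1_{aC}$ is a $P$-potential of period zero, and so is bounded. As $p$ is integral, comparing pair by pair gives
$$\|p-\epsilon f\|\le\|p\|+\epsilon(n_+-n_-)$$
for small $\epsilon>0$. It remains to see that $\|p-\epsilon f\|\ge\|p\|$. This is immediate for a star group.

If $p=H$, then $\|p-\epsilon f\|$ is a convex combination of $\|H\|$ and the norms of the cuts $H-\{f\ge k\}$, $k\geq1$. Let $w$ be any base of $P$. By Lemma \ref{ends}, $1_C$ is constant on an $S_w$-orbit off an $M$-finite set, and by hypothesis the constant is $0$. Hence $f(w^\pm)=0$ and $\bar\theta(\{f\ge k\})=0$. So all these cuts have the same $\bar\theta$ as $H$, and none has smaller norm.
\end{proof}

Two functions $p,p'$ are \emph{compatible} if $\Omega=\{p=a\}\cup\{p'=a'\}$ for some $a,a'$. For cuts $H,H'$ this says that one of the four \emph{corners} $H\cap H'$, $H-H'$, $H'-H$, $\Omega-(H\cup H')$ is empty.

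\begin{prop}\label{uncross}
Potentials which are taut for the same weight, and whose groups interact, are compatible.
\end{prop}

\begin{proof}
Call them $p,p'$, with groups $P,P'$, and put $M=P\cap P'$. In the first two cases the period of $p$ vanishes on $M$. Moreover $p'=p'(P)$ at $g^nx$ whenever $g\in P-P'$ and $n$ is large, and by inverting $g$ we can arrange that $p(g^nx)\le p(x)$, or that $p(g^nx)\ge p(x)$.

\medskip\noindent{\em Case 1. Neither group contains the other.}
By adding constants or passing to complements, assume $p(P')=p'(P)=0$. The set $C=\{p>0\}\cap\{p'>0\}$ is $M$-invariant and meets every $P$-finite or $P'$-finite set in an $M$-finite set. It is therefore an $M$-cut, and Lemma \ref{push} applies to both potentials.

Sort the pairs leaving $C$ according to whether, at the far end, neither potential is positive, only $p$ is, or only $p'$ is. Call the total weights $n_0,n_1,n_2$. The lemma gives $n_0+n_2\le n_1$ and $n_0+n_1\le n_2$, so $n_0=0$. There are points where neither is positive, namely $g^nx$ with $p(x)=0$. All weights are positive, so $C$ is empty. Changing signs for star groups, we conclude that $\{p\ne0\}\cap\{p'\ne0\}=\emptyset$.

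\medskip\noindent{\em Case 2. $P'$ is a proper subgroup of $P$.}
Then $P'$ is a cut group, and we may take $p'=H'$ with $p'(P)=0$. Suppose $p$ is not constant on $H'$. For a suitable $r$, both $C=H'\cap\{p>r\}$ and $C^*=H'-C$ are nonempty $P'$-cuts. Let $n,n_0,n_1$ be the total weights of the pairs from $C$ to $C^*$, to $\{p\le r\}-H'$, and to $\{p>r\}-H'$. Pushing $C^*$ along a ray $g^nx$ shows that $n_0>0$. Lemma \ref{push} gives $n+n_0\le n_1$, so
$$\|C^*\|=\|H'\|+n-n_0-n_1\le\|H'\|-2n_0<\|H'\|.$$
Symmetrically $\|C\|<\|H'\|$. As $\bar\theta(H')=\bar\theta(C)+\bar\theta(C^*)$, this contradicts thinness.

\medskip\noindent{\em Case 3. $P=P'$.}
Now we have thin cuts with $\|H\|\le\|H'\|$, say. If all corners are nonempty, the norms of two opposite corners sum to less than $\|H\|+\|H'\|$. By thinness each side of $H'$ contains a corner of norm at least $\|H'\|$. The corners opposite these two have norm less than $\|H\|$, and so are the remaining two corners. They lie on different sides of $H'$ and are not opposite, so their union is a side of $H$. This contradicts the thinness of $H$.
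\end{proof}

\begin{lemma}\label{corner}
Let $H,H'$ be cuts with $\bar\theta\neq0$ and with interacting groups $P,P'$. Call a corner \emph{small} if it is $(P\cap P')$-finite. Smallness depends only on the classes of the cuts. At most one corner is small, unless the cuts define the same wall.
\end{lemma}

\begin{proof}
Suppose $H\cap H'$ is small. If $P\subseteq P'$, a $P$-finite change of $H$ is itself small. Otherwise $1_{H'}(P)=0$, since $H$ contains a $P$-orbit, and then $P$-finite sets meet $H'$ in small sets. This proves the first assertion. It also shows that when $P\not\subseteq P'$, only one side of $H'$ can contain a small corner, and this side is not a union of two small sets. The case $P=P'$ is clear.
\end{proof}

A \emph{family} is an $A$-invariant set of potentials for cut and star groups, finite modulo $A$ and constants, whose members are compatible whenever their groups interact.

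\begin{lemma}\label{closure}
Let $v$ be dominant, and let $f$ be a linear combination of transfers to $S_v$ of members of a family $\F$ having bases $u\preceq v$. Adjoining the translates of $f$ to $\F$ gives a family.
\end{lemma}

\begin{proof}
Let $p'\in\F$ have a group $P'$ whose base does not commute with $v$, and put $T=\{p'\ne p'(S_v)\}$. Let $p\in\F$ have group $P$ with base $u\preceq v$. Then $P$ interacts with $P'$. As $P$ contains $v$ or $L_v$, there is a $g\in P-P'$. Write $\Omega=\{p=a\}\cup\{p'=a'\}$. If $p$ is not constant, then $\{p\neq a\}$ contains $g^nx$ for some $x$ and all large $n$, which forces $a'=p'(S_v)$. So $p$ is constant on $T$, and so are its $S_v$-translates. Hence $f$ is constant on $T$ and is compatible with $p'$. Now repeat the argument with $p'$ a translate of $f$.
\end{proof}

\section{Walls and Skewed Metrics}\label{walls}

Let $X$ be a marked $\Gamma$-complex. If the marking is twisted, we read the notation below in the generating set given by the marking. We use these facts from \cite[\S\S2--3]{BCV1}: $X$ is special and locally CAT(0); edges at a vertex span a square exactly when their labels are adjacent; and each edge lies on a characteristic cycle for any base of its label. Sliding these cycles across squares gives the following description of $\tX$.

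Each hyperplane $h$ has stabilizer $L_v$ for some $v\in\overline V$, its \emph{base}. Its carrier lies in a product $\ell\times h$, where $\ell$ is a $v$-invariant edge path crossing $h$ once. Two hyperplanes cross exactly when their bases are distinct and commute. Every cube lies in a product of such lines, so there are no free faces. The bases of a maximal cube generate a maximal abelian subgroup, since an element stabilizing all the hyperplanes of the cube fixes its center.

If $v$ is dominant, the hyperplanes crossing $\ell$ are exactly those with base $v$, and we put $N_v=\ell\times h$. A hyperplane with base $u\preceq v$ is said to be \emph{below} $S_v$, as are its dual edges. For minimal $u$ this means that $L_u$ lies between $S_v$ and its center, so it does not depend on the generating set. The carrier of such a hyperplane lies in $N_v$. Indeed, if $u\ne v$ and $x$ is a vertex of the carrier, a hyperplane separating $x$ from $vx$ has its base in $L_u\subseteq S_v$ and is not stabilized by $v$, so has base $v$.

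Halfspaces are cuts, and we speak of the \emph{walls of $X$}. They are unchanged when other hyperplanes are collapsed. To describe them, identify an orbit in $\Omega$ with $A$. For $s\in V^\pm$ let $D_s$ be the halfspace of the Salvetti consisting of elements with a reduced word beginning with $s$. If $Q$ is $\{v\}$ or a side of a $\Gamma$-partition based at $v$, the corresponding wall is represented by
$$H_Q=\bigcup_{s\in Q}L_vD_s.$$
If $g\in N(L_v)-L_v$ begins with $s\notin L_v$, then $gH_Q$ is constant off $D_s$, so it cannot have the class of $H_{Q'}$ unless $Q'$ or its opposite side is $\{s\}$. It follows, by inspecting the Salvetti in that remaining case, that distinct hyperplanes of $\tX$ have distinct walls unless their base is central.

A \emph{system} is a spanning family of cuts for the cut groups, each with $\bar\theta\ne0$. It is \emph{standard} if its walls are those of a vertex of $K_\Gamma$.

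\begin{lemma}\label{systems}
If one system contains another and either is standard, then both are. A vertex of $K_\Gamma$ is determined by its walls, and the order on $K_\Gamma$ is inclusion of walls. Every basis among the walls of a vertex comes from a marked Salvetti of which that vertex is a blowup.
\end{lemma}

\begin{proof}
Suppose a system contains the walls of a marked Salvetti, which we take to have the identity marking. Let $H$ be a member with group $P$. Since $\bar\theta(H)\neq0$, after translating and possibly complementing we have $P=L_v$ with $v\in V$, $1_H(v^+)=1$ and $1_H(v^-)=0$. Write $\subseteq_a$ for inclusion up to a $P$-finite set. By Lemma \ref{corner}, for each $n$ either $v^nD_v\subseteq_aH$ or $H\subseteq_av^nD_v$. The first holds for $n\gg0$ and the second for $n\ll0$. After a further translation, then, $D_v\subseteq_aH$ and $D_{v^{-1}}\subseteq_aA-H$.

For any other letter $s\notin lk(v)^\pm$, the complement of $D_s$ contains both $D_v$ and $D_{v^{-1}}$. So the small corner of $H$ and $D_s$ lies in $D_s$, and $D_s$ is almost contained in one side of $H$. If two such letters are adjacent, $D_s\cap D_{s'}$ is not $P$-finite, and they choose the same side. The sets $PD_s$ cover $A-P$. Hence $H$ has the class of $H_Q$, where $Q=\{s:D_s\subseteq_aH\}$, and this is a wall of the Salvetti or of a $\Gamma$-partition. If two of these partitions have nonadjacent bases, they have disjoint sides, because a letter $s\in Q\cap Q'$ puts the ray $s^n$ in $H_Q\cap H_{Q'}$. So the system is that of a blowup of our Salvetti.

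Any two bases are joined by single exchanges. The wall of $v$ can be exchanged for $H_Q$ exactly when $v$ is a base of the partition. This exchange is a Whitehead move and gives another Salvetti \cite[Lemma 3.2]{CSV}. A $\Gamma$-complex is a blowup of any Salvetti to which it collapses \cite[Proposition 3.3]{BCV2}. So every basis comes from a Salvetti as claimed, and the first assertion follows.

Finally, the walls of a marked Salvetti determine its length function, as the growth rate of the number of them separating $x$ from $g^nx$. The length function determines the marked Salvetti \cite[\S6]{CSV}. If the walls of $X$ are among those of $X'$, both are therefore blowups of one Salvetti, and the partitions of $X$ are among those of $X'$.
\end{proof}

Let $c_X$ be a nonnegative integer $A$-invariant function on pairs of vertices of $\tX$, finitely supported modulo $A$. Write $\|\cdot\|_X$ for the resulting norm. Call $c_X$ \emph{adapted} to a cut group $P$ if the following holds whenever $h_1,\dots,h_r$ are hyperplanes with group $P$ whose values of $\bar\theta$ form a basis. If $H$ is a $P$-cut and $\bar\theta(H)$ has a nonzero coefficient on $\bar\theta(h_k)$, then $\|H\|_X\ge\|h_k\|_X$, with equality only if $H$ is a halfspace.

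\begin{lemma}\label{edges}
The indicator function of the edges of $\tX$ is adapted to every cut group.
\end{lemma}

\begin{proof}
By Lemma \ref{systems} we may take the $h_k$ to be Salvetti walls. The hypothesis then says that $1_H(v^+)\ne1_H(v^-)$ for the base $v$ of some translate $h$ of $h_k$ with group $P$. So $H$ cuts each of the disjoint lines $\ell\times\{y\}$ in $\ell\times h$, and these fall into $\|h_k\|_X$ orbits under $P$.

In case of equality, $H$ cuts one edge on each line and no others, so no two cut edges meet. A square has an even number of cut edges, so the edge opposite a cut edge is cut. The cut edges thus form a union of hyperplanes. A hyperplane crossing one line crosses them all, so there is just one. Its stabilizer contains $P$ with finite index, and hence equals $P$.
\end{proof}

\begin{lemma}\label{perturb}
Let $\Omega$ contain the vertex sets of $\tX_1,\dots,\tX_m$ disjointly, let each $c_{X_i}$ be adapted to $P$, let $c_0$ be a weight, and let $\tau>0$. For small $\epsilon>0$ the following holds. If $t_i\ge0$, $t_j\ge\tau$, and the $X_i$ with $t_i>0$ share a basis of walls for $P$, then every thin $P$-cut for $\sum t_ic_{X_i}+\epsilon c_0$ defines a wall of $X_j$.
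\end{lemma}

\begin{proof}
Represent the common basis by cuts $H_k$ which are halfspaces in each of these $\tX_i$. Only finitely many choices are needed, so we can arrange $\epsilon\|H_k\|_{c_0}<\tau$. If $H$ is not a wall of $X_j$, then $\|H\|>\|H_k\|$ for every $k$ occurring in $\bar\theta(H)$. So $H$ is not thin.
\end{proof}

\begin{prop}\label{thin}
For every weight $c$, the thin cuts form a standard system.
\end{prop}

\begin{proof}
They form a system by Lemma \ref{finite} and Proposition \ref{uncross}. Regard one orbit in $\Omega$ as the vertex set of the universal cover of the Salvetti $X$. By Lemmas \ref{edges} and \ref{perturb}, the system for $c_X+\epsilon c$ is standard. Along the segment from this weight to $c$, Lemmas \ref{finite} and \ref{systems} show that being standard is a locally constant property.
\end{proof}

We turn to skewed metrics. Give the hyperplanes of $X$ positive widths, with total $1$ for each dominant vertex. For a hyperplane $h$ of $\tX$ with minimal base, let $\pi_h$ measure the width crossed in its carrier. For dominant $v$, let $b_v$ measure the signed width crossed in hyperplanes with base $v$. Then $b_v$ is an $S_v$-potential whose period is the exponent sum $v^*$. Choose $A$-invariant real coefficients $\xi$, and positive definite forms $q_P$, equivariantly for the star groups $P$. Set
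\begin{equation}\label{metric}
\begin{gathered}
d\pi_v=db_v+\sum_{h\prec v}\xi(h,v)\,d\pi_h+\sum_{u\prec v}\xi(u,v)\,db_u,\\
ds^2=\sum_hd\pi_h^2+\sum_Pq_P(d\pi_P),\qquad \pi_P=(\pi_v)_{S_v=P}.
\end{gathered}
\end{equation}
Here $h$ runs over hyperplanes with minimal base, and $u$ over dominant elements. By \eqref{conj}, the first line expresses $\pi_v$ as a finite combination of transfers.

These are the allowable structures of \cite[\S5]{BCV1}, written in coordinates. The first condition there is that, in a maximal cube, the subspaces $K_v$ spanned by the edges with bases $\succeq v$ are pairwise orthogonal modulo their intersections. Equivalently, the spaces $K_v\ominus\sum_{w\succ v}K_w$ decompose the cube orthogonally, and the $d\pi$ are the components. The second is that edges with the same dominant base make the same angles with other edges, which says that the coefficients have the form shown.

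The level sets of $\pi_h$ in the open carrier will be called \emph{sheets}. Absorbing the terms $\xi(h,v)\pi_h$ into the $b_v$ shows that the carrier is the metric product of a sheet and an interval. As $\tX$ has no free faces, it is geodesically complete \cite[II.5.10]{BH}. So sheets are convex and geodesically complete.

For a star group $P$, let $W_P$ be the space of restrictions of periods to the center $Z(P)$. It has basis $\{v^*:S_v=P\}$. A \emph{datum} consists of the following, chosen $A$-equivariantly:
\begin{itemize}
\item nonnegative widths on the walls of cut groups with minimal base, whose support spans and is finite modulo $A$;
\item for each star group $P$, a linear section $s_P:W_P\to\mathcal H(P)$ of the restriction map, and an inner product $q_P$ on $W_P^*$.
\end{itemize}
The data form a convex set on which $Out(A)$ acts affinely. A marked skewed complex has a datum, with $s_P(v^*)=\pi_v$.

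We record one consequence of the formulas for $\theta$. Choose a basis among the walls in the support of a datum, and take the classes $s_{S_u}(u^*)$. Transfer to $S_v$ those with base $u\preceq v$. Transfer preserves $\theta$, so the matrix of their periods is block triangular, with invertible diagonal blocks, for the preorder $lk(u)\subseteq st(u')$. Hence
\begin{equation}\label{periods}
\begin{gathered}
\hbox{these periods span all the periods of $S_v$,}\\
\hbox{and those with $u\prec v$ span $\langle u^*:u\prec v\rangle$.}
\end{gathered}
\end{equation}

A function on $\tX$, or on its vertices, is \emph{carried} by a set of hyperplanes if it is constant on each cube meeting none of them. A $P$-potential is \emph{$X$-flat} if it is carried by the hyperplanes below the star group $P$. For example, each $\pi_v$ is $X$-flat. By \eqref{conj}, the $X$-flat $P$-potentials form a finite-dimensional space.

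\begin{lemma}\label{flat}
Consider $X$-flat potentials and potentials carried by a single hyperplane. Any two whose groups interact are compatible.
\end{lemma}

\begin{proof}
This is clear for two single hyperplanes. Otherwise let $\mathcal W,\mathcal W'$ be the carrying sets. The carriers in $\mathcal W$ lie in a connected subcomplex $N$, namely $N_v$ or a single carrier, and $N$ is crossed by no member of $\mathcal W'$. Define $N'$ likewise. The second function is constant on the intersection of the $\mathcal W'$-halfspaces containing $N$. Any other point lies in the carrier of some $k\in\mathcal W'$ or beyond it. That region is connected, meets $N'$, and meets no member of $\mathcal W$. So the first function has the same value there as on $N'$.
\end{proof}

\begin{prop}\label{inject}
Two marked skewed complexes have the same datum if and only if they are isometric by a map preserving the markings. Thus there is an equivariant injection $\D$ from $\OG$ to the set of data.
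\end{prop}

\begin{proof}
We first recover the datum from the metric. Let $P=S_v$ be a star group. The map $(\pi_{P'})_{P'\supseteq P}$ is $1$-Lipschitz, and $Z(P)$ acts on its Euclidean target by translations. Each point of $N_v$ lies in a product of lines, one for each $w\succeq v$, which this map takes isometrically onto the target. Hence $N_v\subseteq Min(Z(P))$. Conversely, all the other coordinates must be constant on an axis of $v$. So $b_v$ is strictly monotone on the axis, which therefore lies in $N_v$.

By the flat torus theorem \cite[II.7.1]{BH}, $N_v=Min(Z(P))$ is a product with one factor $Z(P)\otimes\R$. Our map, being $1$-Lipschitz and isometric on each of these flats, is the projection to that factor. So $q_P$ is the quotient inner product on $W_P^*$, and $\pi_P|N_v$ is the projection to this quotient. Off $N_v$, the function $\pi_P$ is locally constant. Thus $s_P$ and $q_P$ depend only on the metric.

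Now let $X,X'$ be two skewed structures on one marked metric space. Let $x$ be interior to maximal cubes of both, and lie in a sheet $Y'$ of a hyperplane $h'$ of $X'$. Let $Y$ be a sheet of $X$ through $x$, with base $u$. If $Y$ is transverse to $Y'$, it contains a geodesic line which goes arbitrarily far from $Y'$ on both sides. The same is then true of an orbit of $L_u$, and Lemma \ref{ends} forces $u\in Stab(h')$.

The dominant bases of the $X$-cube also lie in $Stab(h')$. Indeed they generate the same group as those of the $X'$-cube, namely the product of the $Z(P)$ with $x\in Min(Z(P))$. But $Stab(h')$ contains no maximal abelian subgroup, since the base of $h'$ centralizes it. So some sheet $Y$ agrees with $Y'$ near $x$. Both have product neighborhoods, so a geodesic starting along one stays in it, and $Y=Y'$. The two structures thus have the same sheets, apart from a set of transverse measure zero, and they assign the same width to each wall.

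Conversely, suppose $X$ and $X'$ have the same datum. Their hyperplanes with minimal base then correspond. Inverting \eqref{metric} writes each $b_v$ as a combination of transfers of the $\pi_h$ and $\pi_u$. The same combination on $\tX'$ gives a function $b_v'$ with the same class, and we match the additive constants. For a hyperplane $k$ of $\tX$, let $\tau_k:\tX\to[0,1]$ measure position across its carrier. It is obtained by truncating and rescaling some $\pi_h$ or $b_v$, so it has a counterpart $\tau_k'$ on $\tX'$.

Let $k,l$ be disjoint, and oriented so that $\tau_k\tau_l=0$. Then $\tau'_k\tau'_l=0$. This is clear if both come from one $b_v$. Otherwise the level cuts of $\tau'_k,\tau'_l$ have an empty corner by Lemmas \ref{flat} and \ref{closure}, and it is the expected corner by Lemma \ref{corner}. Since the classes agree, for any $x\in\tX$ and $x'\in\tX'$ we have $\tau'_k(x')=\tau_k(x)$ for all but finitely many $k$. So the $\tau'_k(x')$ are the coordinates of a unique point $F(x')$ of the CAT(0) cube complex $\tX$.

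The map $F$ is equivariant and preserves every $d\pi$, so it is $1$-Lipschitz. There is a similar map in the other direction. Either composite changes each $\pi_h$ and $b_v$ by a constant. By equivariance it preserves their values off a set which is finite modulo their group, so the constant is zero unless $v$ is central. The composites are therefore translations along the central factor, and $F$ is an isometry.
\end{proof}

For a family $\F$, let $\Y(\F)$ be the set of data whose widths are supported on walls of $\F$, and whose maps $s_P$ take values in the span of the classes of $P$-potentials in $\F$. It is convex and finite-dimensional.

\begin{prop}\label{realize}
If a family $\F$ contains cuts representing all the walls of a marked Salvetti, then $\Y(\F)\subseteq\D(\OG)$, and $\D^{-1}$ is continuous on $\Y(\F)$.
\end{prop}

\begin{proof}
After applying an automorphism, the Salvetti $\sigma$ has the identity marking. Let $y\in\Y(\F)$, and choose a basis among the walls in its support. We work upward in the order $\prec$. By \eqref{periods}, we can subtract from $s_{S_v}(v^*)$ a unique combination of transfers of these walls and of the earlier $b_u$ so as to obtain a potential $b_v$ with period $v^*$. This defines coefficients $\xi$, which vanish on the walls outside the basis.

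Let $b_v^0$ be the transfer to $S_v$ of the cut representing the $v$-wall of $\sigma$. Its level cuts are the $\langle v\rangle$-translates of that cut. Put $b_v^t=(1-t)b_v^0+tb_v$. Its level sets are $L_v$-cuts with $\bar\theta(v)=1$. Let $\Sigma_t$ consist of the translates of these level cuts, together with the cuts with minimal base coming from $y$ and from $\sigma$. By Lemma \ref{closure}, $\Sigma_t$ is a system. Each level cut persists under a small change of $t$, so $\Sigma_t\subseteq\Sigma_{t'}$ for $t'$ near $t$. As $\Sigma_0$ contains the walls of $\sigma$, Lemma \ref{systems} shows that every $\Sigma_t$ is standard.

Discard from $\Sigma_1$ the walls with minimal base outside the support of $y$. What remains is the system of a $\Gamma$-complex $X$. Give a wall with minimal base its width in $y$, and give a wall with base $v$ dominant the measure of the set of levels of $b_v$ defining it. With our $\xi$ and the $q_P$ of $y$, formula \eqref{metric} makes $X$ a skewed complex with datum $y$.

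If $y_n\to y$, we can use one basis for all large $n$. The $b_v$ and $\xi$ then converge, and only finitely many level cuts occur modulo $A$. So along subsequences $X$ is constant and its widths converge. A hyperplane whose width tends to zero is either dominant or outside the basis, so its edge length tends to zero too. The complexes thus converge to the one constructed for $y$, in $\mathcal T_\Gamma$ and hence in $\OG$.
\end{proof}

This applies in two situations. For a marked $\Gamma$-complex $X$, take the halfspaces and a finite spanning set of $X$-flat potentials for each star group. This is a family by Lemma \ref{flat}, and we call the resulting set $\Y_X$ the \emph{chart} of $X$. For a weight $c$ and a set of periods $\Lambda$ containing all the $v^*$, take the taut potentials. Propositions \ref{uncross} and \ref{thin} apply, and we call the resulting set $\C(c)$. It is nonempty by Lemma \ref{finite}.

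\begin{cor}\label{top}
Every point of $\OG$ has a neighborhood which $\D$ maps homeomorphically onto an open subset of a finite union of charts.
\end{cor}

\begin{proof}
By \eqref{metric}, $\D\Theta$ maps the closed cell of $X$ continuously into $\Y_X$. The closed cells of $\mathcal T_\Gamma$ are locally finite. The fibration $\Theta$ has contractible base, so it has a continuous section. Thus $\D$ is continuous, and locally takes values in finitely many charts. Charts are closed in the set of data, so $\D^{-1}$ is continuous on a finite union of them.
\end{proof}

\section{The contractibility lemmas}

\begin{proof}[Proof of Theorem \ref{main}]
We treat the two assertions together. For the assertion about $K_\Gamma$, we discard the star groups and let a datum be a choice of widths on the walls of \emph{all} cut groups. Then $\Y_X$ and $\C(c)$ consist of the data supported on the walls of $X$ and on the thin walls. By Lemma \ref{systems} and Proposition \ref{thin}, these lie in the space of rectilinear $\Gamma$-complexes with untwisted markings, which retracts equivariantly onto $K_\Gamma$ \cite{CSV}.

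In either case, a sphere in the fixed point set gives a map into $\Y_{X_1}^G\cup\dots\cup\Y_{X_m}^G$ for some $X_1,\dots,X_m$. For $\OG$ this uses Corollary \ref{top}. That corollary also shows that $\OG^G$ is locally an open subset of a polyhedron, and so has the homotopy type of a CW complex. It therefore suffices to find a fixed point and to contract such spheres.

There is a group $E$ containing $A$ as a normal subgroup of finite index whose image in $Out(A)$ is $G$. To see this, write $A=A_0\times Z(A)$ and enlarge the center to $\frac1{|G|}Z(A)$. Automorphisms of $A$ extend to the larger group. The obstruction in $H^3(G;Z(A))$ to forming an extension \cite[IV.6]{Br} is multiplied by $|G|$, so it vanishes, and we let $E$ be an extension of the larger group by $G$.

Put $\Omega=E\times_A\coprod_i\tX_i^{(0)}$, and let $\Lambda$ consist of the $E$-translates of the periods $v^*$. For an $E$-invariant weight $c$, the nonempty convex set $\C(c)$ is $G$-invariant, so it contains a fixed point. This proves that the fixed point set is nonempty.

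Let $\Delta$ be the simplex with vertices $1,\dots,m$, and let $c_t$, $t\in\Delta$, be the weights of Lemma \ref{weights} below. That lemma and Lemma \ref{finite} show that the sets $Y_i=\Y_{X_i}^G$ and $C(t)=\C(c_t)^G$ satisfy the hypotheses of Lemma \ref{convex}. So the sphere contracts in a finite union of these sets. Applying $\D^{-1}$, or the retraction to $K_\Gamma$, contracts it in the fixed point set.
\end{proof}

\begin{lemma}\label{weights}
There are $E$-invariant weights $c_t$, affine in $t\in\Delta$, such that $\C(c_t)\subseteq\Y_{X_j}$ whenever $t_j\ge1/2m$ and $\bigcap_{t_i>0}\Y_{X_i}^G\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $c_0$ be an $E$-invariant weight, for instance one decaying exponentially in an $E$-invariant graph metric. We take
$$c_t=\sum_it_i\sum_{g\in E/A}g\,c_{X_i}+\epsilon c_0.$$
The set $\Omega$ consists of the vertex sets of the translates of the $\tX_i$. A $G$-fixed datum in the chart of $X_i$ lies in the charts of all its translates. So under our hypothesis there is a datum $y$ common to the charts of all the complexes which occur in $c_t$ with positive coefficient. Call these complexes \emph{active}. They share a basis of walls, taken from $y$. For $K_\Gamma$, the result is now immediate from Lemmas \ref{edges} and \ref{perturb}.

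For $\OG$ we must modify the $c_{X_i}$. Let $\chi\in\Lambda$ be a period of $P$. By \eqref{periods}, some combination of transfers of classes from $y$ has period $\chi$. It has an $X$-flat representative on each active $X$. Matching constants and taking integer parts gives an integer potential $p_\chi$ on $\Omega$ which has period $\chi$ and is $X$-flat on every active $X$. Only finitely many choices are needed modulo $A$. Let $K$ bound all their differences along edges.

Let $X$ be one of the $X_i$, and let $e=[x,x']$ be an edge of $\tX$ with base $u$. The dominant $w\succeq u$ generate a free abelian group $Z_e$. It contains $Z(P)$ whenever $e$ is below $P$, and each period of $P$ in $\Lambda$ is nonzero on $Z(P)$. So we can choose $z_e\in Z_e$, equivariantly, with $|\chi(z_e)|\ge K$ for all these finitely many periods. Define $c_X$ by adding up the following contributions:
\begin{itemize}
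\item $1$ on each of $\{x,z_ex'\}$ and $\{x,z_e^{-1}x'\}$, for each edge $e$;
\item a large integer $B$ on $\{x,wx\}$, for each dominant $w$ and vertex $x\in N_w$.
\end{itemize}
Call the latter pairs \emph{heavy}. Since the carrier of $e$ lies in $N_w$ for all dominant $w\succeq u$, a chain of heavy pairs joins $x'$ to $z_e^{\pm1}x'$.

A hyperplane with minimal base separates no heavy pair. If a cut separates no heavy pair, its norm is twice its norm in Lemma \ref{edges}. Otherwise its norm is at least $B$. So for large $B$, $c_X$ is adapted to every cut group with minimal base. By Lemma \ref{perturb}, for small $\epsilon$ the thin walls with minimal base are walls of $X_j$.

Now let $p$ be an integer potential for $P=S_v$ with period $\chi\in\Lambda$. A heavy pair with $w\preceq v$ contributes $B|\chi(w)|$ to $\|p\|_X$. An edge $e$ below $P$ contributes
$$|dp(e)+\chi(z_e)|+|dp(e)-\chi(z_e)|\ge2|\chi(z_e)|,$$
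with equality if $|dp(e)|\le K$. Let $\mu_X$ be the sum of these lower bounds over the $P$-orbits. The remaining pairs are the heavy ones with $w\not\preceq v$, and those coming from edges not below $P$. For such an edge no generator of $Z_e$ is $\preceq v$. Hence the remaining pairs all contribute zero if and only if $p$ is $X$-flat.

It follows that $\|p\|_X\ge\mu_X$ always, that $\|p\|_X\ge\mu_X+1$ unless $p$ is $X$-flat, and that $\|p_\chi\|_X=\mu_X$ for every active $X$. Take $\epsilon$ so small that $\epsilon\|p_\chi\|_{c_0}<1/2m$ for all our choices. Then every taut potential for $c_t$ with period in $\Lambda$ is $X_j$-flat, and so $\C(c_t)\subseteq\Y_{X_j}$.
\end{proof}

\begin{lemma}\label{convex}
Let $Y_1,\dots,Y_m$ be convex subsets of a finite-dimensional vector space, each closed in their union $Y$. For $t\in\Delta$ let $C(t)$ be a nonempty convex subset, with only finitely many different sets occurring. Suppose that
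\begin{enumerate}
\item $C(t')\subseteq C(t)$ for all $t'$ near $t$, and
\item $C(t)\subseteq Y_j$ whenever $t_j\ge1/2m$ and $\bigcap_{t_i>0}Y_i\neq\emptyset$.
\end{enumerate}
Then every map $f:S^k\to Y$ is null-homotopic in $Y\cup\bigcup_tC(t)$.
\end{lemma}

\begin{proof}
For a simplex $s$ of a triangulation of $S^k$, let $J(s)$ be the set of $i$ such that $f(s)$ meets $Y_i$. If the triangulation is fine enough, the $Y_i$ with $i\in J(s)$ have a common point. Their union $Y(s)$ is then contractible. Send each vertex $z$ to a vertex $i$ of $\Delta$ with $f(z)\in Y_i$, extend linearly, and then extend to a map $\phi$ of the ball into $\Delta$.

Triangulate the ball finely, refining the triangulation of the sphere. For each vertex $z$ choose $g(z)\in C(\phi(z))$, and extend $g$ linearly. By (1) and a Lebesgue number argument, $g$ maps each simplex into a single $C(t)$. On each small simplex inside $s$, some coordinate $j\in J(s)$ of $\phi$ stays at least $1/2m$. So $g(s)\subseteq Y(s)$ by (2). The maps $f$ and $g|S^k$ are thus both carried by the contractible sets $Y(s)$, and are homotopic.
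\end{proof}

These two lemmas complete the proof of Theorem \ref{main}, and with it that of Corollary \ref{aut}.

\end{document}
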